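\documentclass[11pt,letterpaper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\PP{\mathbb P}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\HH{\mathcal H}
\def\N{\mathcal N}
\def\OO{\mathcal O}
\def\Q{\mathcal Q}
\def\la{\longrightarrow}
\newcommand\ext[1]{{\textstyle\bigwedge^{#1}}}
\newcommand\tw[1]{\langle #1\rangle}

\begin{document}

\title{Equations of low degree and Hartshorne's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
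Hartshorne conjectured in 1974 that a smooth projective variety whose dimension exceeds twice its codimension is a complete intersection. We show that, if the dimension of a smooth complex variety $X$ is at least an absolute constant times $\lambda$ times the projective dimension of its coordinate ring, then the minimal equations of $X$ of degree at most $\lambda$ times the initial degree are transversal along $X$. As applications, we obtain Hartshorne's conjecture up to a constant factor for arithmetically Cohen-Macaulay varieties whose equations have comparable, but arbitrarily large, degrees, and a smoothness theorem for the hypersurfaces of least degree through $X$ which needs no assumption on the degrees. The main tool is a numerical criterion for a vector bundle to be nef on a general linear section.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^{n+c}$ be a smooth complex variety of dimension $n$. Motivated by the theorem of Barth \cite{Ba} on the cohomology of $X$, Hartshorne conjectured in \cite{Ha} that $X$ is a complete intersection when $n>2c$. Most of the known cases limit the size of the equations. The conclusion holds if $n$ is large with respect to $\deg X$ (see \cite{Ha,BEL,ESS} and the recent \cite{deg}), or with respect to $c$ and the degrees of the equations \cite{Pa}. The conjecture is true for varieties cut out by quadrics, by Ionescu and Russo \cite{IR}, and for varieties cut out by at most $(n+c)/2$ equations, by Faltings \cite{Fa}. Other evidence is homological, and is insensitive to degrees: for arithmetically Cohen-Macaulay varieties the conjecture follows from the structure of free resolutions if $c=2$ \cite{PS} or $c=3$ \cite{BE}, and for $c=2$ the syzygy theorem of Evans and Griffith \cite{EG} shows that projective normality is enough. These arguments rest on structure theorems which have no counterpart in higher codimension.

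In this paper we prove a homological criterion in arbitrary codimension, with a linear bound. Let $f_1,f_2,\ldots$ be minimal generators of the ideal of $X$, of degrees $d_1\leq d_2\leq\cdots$, and let $\rho$ be the projective dimension of the coordinate ring. Thus $\rho\geq c$, with equality exactly when $X$ is arithmetically Cohen-Macaulay. The main result, Theorem \ref{main}, says that if $\lambda\geq 1$ and
\[n\geq 400(\lambda+1300)\rho,\]
then the $f_i$ of degree at most $\lambda d_1$ have linearly independent differentials at every point of $X$. We give two applications, both for $n\geq 6\cdot 10^5\rho$:
\begin{enumerate}
\item If $d_c\leq 200d_1$, for instance if the ideal is generated in one degree, then $X$ is a complete intersection (Corollary \ref{c:ci}).
\item Whatever the degrees are, every hypersurface of degree $d_1$ containing $X$ is smooth along $X$, at most $c$ of them are linearly independent, and $\deg X$ is a multiple of $d_1$ not smaller than $(d_1/48)^c$ (Corollary \ref{c:least}).
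\end{enumerate}
In both statements linear growth in $\rho$ is optimal. We do not settle the conjecture itself, even for arithmetically Cohen-Macaulay varieties: our constant is far from $2$, and the bound which forces a complete intersection depends on the ratio $d_c/d_1$.

In Section \ref{s:nef} we study a nef vector bundle of small rank whose Chern classes are multiples of powers of the hyperplane class. Theorem \ref{t:roots} determines its nef threshold on a general linear section of dimension $\lfloor n/4\rfloor$: up to absolute constants, it is the least modulus of a Chern root. The lower bound combines a variant in higher codimension of the count behind Siu's bigness criterion with the Grassmannian technique of Riedl and Yang \cite{RY}. The upper bound adapts an argument of Bloch and Gieseker \cite{BG} to complex roots.

In Section \ref{s:normal} we restrict the minimal free resolution of $X$ to $X$ itself. This compares the conormal bundle with its higher exterior powers, which are more negative, and so improves any estimate for the positivity of the normal bundle. The gain beats the constants lost in Section \ref{s:nef}, and the outcome is Theorem \ref{t:positive}: on a general linear section, the normal bundle is still nef after a twist by $-d_1/12$.

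In Section \ref{s:hartshorne} we deduce Theorem \ref{main} and its applications by restricting the resolution further, to the zero locus of the differential of a minimal generator. This last step is modelled on the use of order ideals in \cite{EG}.

\section{Nefness on general linear sections}\label{s:nef}

\noindent{\bf Notation.} Unless otherwise stated, varieties are integral and projective over $\CC$. We often write line bundles additively, and we omit pull-backs from the notation. If $X$ is embedded in a projective space, $H$ is the hyperplane class. For a vector bundle $\E$ on $X$, we denote by $\PP(\E)$ the bundle of one-dimensional quotients and by $\xi$ its tautological line bundle. Given a real number $t$, we say that $\E\tw{-t}$ is {\it nef} if $\xi-tH$ is nef. In this case $\xi-t'H$ is ample for all $t'<t$. Our reference for positivity is \cite{La}.

\smallskip

For $k=1$, the following count is the one used in the proof of Siu's criterion \cite[Theorem 2.2.15]{La}. We will take $k$ proportional to $p$, so that $\binom pk^{1/k}$ stays bounded.

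\begin{lemma}\label{l:count}
Let $U$ be an integral projective scheme of dimension $p$ over an infinite field, $A$ a nef line bundle and $B$ a globally generated line bundle on $U$. Let $Z\neq\emptyset$ be the zero scheme of $k\geq1$ sections of $B$ which form a regular sequence at each point of $Z$. If $t>0$ and
\[A^p>\binom pk t^k A^{p-k}B^k,\]
then $H^0(Z,qA-jB)\neq0$ for some integers $q>0$ and $j\geq qt$.
\end{lemma}
\begin{proof}
Suppose not, and let $\mathcal J$ be the ideal sheaf of $Z$. The sheaf $\mathcal J^j/\mathcal J^{j+1}$ is a sum of $\binom{j+k-1}{k-1}$ copies of $\OO_Z(-jB)$, and no nonzero section of $qA$ lies in all the powers of $\mathcal J$, because $U$ is integral. Moreover $h^0(Z,qA-jB)\leq h^0(Z,qA)$ for $j\geq0$, since a general section of $B$ is a nonzerodivisor on $Z$. Therefore
\[h^0(U,qA)\leq h^0(Z,qA)\sum_{0\leq j<qt}\binom{j+k-1}{k-1}.\]
Divide by $q^p$ and let $q\to\infty$. By asymptotic Riemann-Roch for nef line bundles we get
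\[\frac{A^p}{p!}\leq\frac{A^{p-k}B^k}{(p-k)!}\cdot\frac{t^k}{k!},\]
contrary to the hypothesis.
\end{proof}

The lemma gives information at a general point of a general complete intersection. To reach all the points we cut a few more times. The codimension estimate in the next proof is the Grassmannian technique of \cite[Section 2]{RY}.

\begin{proposition}\label{p:nef}
Let $Y$ be a variety, $A$ a nef $\QQ$-divisor and $B$ a line bundle generated by a finite-dimensional space of sections $V$. Let $t>0$, and let $1\leq k\leq r$ be integers with $\dim Y\leq 2r-k$. Assume that
\[A^p\cdot U>\binom pk t^kA^{p-k}B^k\cdot U\]
for every subvariety $U\subseteq Y$ of dimension $p\geq k$. Then $A-tB$ is nef on the zero locus $Y_\ell$ of a general $\ell\in V^r$.
\end{proposition}
\begin{proof}
After rescaling $A$ and $t$, we may assume that $A$ is a line bundle. Call a curve {\it bad} if $A-tB$ has negative degree on it. We show by Noetherian induction on the closed subset $U\subseteq Y$ that $U\cap Y_\ell$ contains no bad curve for general $\ell\in V^r$. We may assume that $U$ is a variety, of dimension $p$. For $x\in U$ let $V_x\subset V$ be the hyperplane of the sections vanishing at $x$, and consider
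\[T=\{(x,\ell')\in U\times V^k:\ell'\in V_x^k\}.\]
This is a subbundle of corank $k$ of the trivial bundle $U\times V^k$ on $U$, so it is integral and locally defined by a regular sequence. If $T\to V^k$ is not dominant, then $U\cap Y_\ell$ is empty for general $\ell$. Otherwise $p\geq k$, and Lemma \ref{l:count} applies over the function field of $V^k$, with $Z$ the generic fibre of $T\to V^k$. Spreading out, we find a nonzero section of some $qA-jB$, with $j\geq qt$, on the preimage in $T$ of a dense open subset of $V^k$. Let $T^\circ$ be the open set where this section does not vanish. As $B$ is nef, $qA-jB$ has negative degree on bad curves, so:
\begin{equation}\label{e:good}
\text{if $(x,\ell')\in T^\circ$, no bad curve of $U\cap Y_{\ell'}$ passes through $x$.}
\end{equation}

Let $U^\circ$ be the image of $T^\circ$ in $U$, a dense open subset. For $x\in U^\circ$ and $i\geq k$, let $\Gamma_i(x)$ be the set of those $\ell\in V_x^i$ such that $(x,\ell')\notin T^\circ$ for every $k$-tuple $\ell'$ of linear combinations of the entries of $\ell$. It is closed and stable under $\mathrm{GL}_i$. We claim that its codimension in $V_x^i$ is at least $i-k+1$. For $i=k$ this holds because $x\in U^\circ$. Each component $\Gamma$ of $\Gamma_{i+1}(x)$ is stable under the connected group $\mathrm{GL}_{i+1}$, and lies in $\Gamma'\times V_x$ for a component $\Gamma'$ of $\Gamma_i(x)$. If $\Gamma=\Gamma'\times V_x$, then $\Gamma$ is stable under translations in the last entry, hence in every entry, which is absurd as $\Gamma\neq V_x^{i+1}$. So the codimension grows at each step, and the claim follows.

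The pairs $(x,\ell)$ with $x\in U^\circ$ and $\ell\in\Gamma_r(x)$ thus form a set of dimension at most
\[p+r(\dim V-1)-(r-k+1)<r\dim V.\]
Hence a general $\ell\in V^r$ lies in no $\Gamma_r(x)$, and by \eqref{e:good} all the bad curves of $U\cap Y_\ell$ are contained in $U\setminus U^\circ$. We conclude by induction.
\end{proof}

\begin{corollary}\label{c:nef}
Let $\E$ be a nef bundle of rank at most $b$ on an embedded variety $X$ of dimension $n\geq100b$. Let $\delta>0$ be rational, $A=\xi+\delta H$ and $k=\lceil 0.48n\rceil$. If
\begin{equation}\label{e:criterion}
(\delta H)^kA^{p-k}\cdot U\leq 120^b\,10^{-k}A^p\cdot U
\end{equation}
for every subvariety $U\subseteq\PP(\E)$ of dimension $p\geq k$, then $\E\tw{-\delta}$ is nef on a general linear section of $X$ of dimension $\lfloor n/4\rfloor$.
\end{corollary}
\begin{proof}
We use Proposition \ref{p:nef} with $Y=\PP(\E)$, $B=H$, $t=2\delta$ and $r=n-\lfloor n/4\rfloor$. We have $2r-k\geq1.02n-1\geq\dim Y$. Since $A$ is ample, it remains to observe that
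\[\binom pk2^k\,120^b\,10^{-k}\leq 2^{1.01n}\,2^{0.07n}\,5^{-0.48n}<1.\qedhere\]
\end{proof}

\begin{definition}
Let $\E$ be a bundle of rank $c\leq\dim X$ on a smooth embedded variety $X$. We say that $\E$ has {\it Chern roots} $a_1,\ldots,a_c\in\CC$ if its total Chern class is $\prod_i(1+a_iH)$ in $H^*(X,\CC)$. In this case
\begin{equation}\label{e:relation}
(\xi-a_1H)\cdots(\xi-a_cH)=0\quad\text{in }H^*(\PP(\E),\CC).
\end{equation}
\end{definition}

\begin{theorem}\label{t:roots}
Let $X$ be a smooth embedded variety of dimension $n\geq100c$, and let $\E$ be a nef bundle of rank $c$ with Chern roots $a_1,\ldots,a_c$. Set $a=\min_i|a_i|$.
\begin{enumerate}
\item $\E\tw{-a/13}$ is nef on a general linear section of $X$ of dimension $\lfloor n/4\rfloor$.
\item If $\E\tw{-t}$ is nef on a smooth connected linear section $X'$ of dimension at least $7c$, then $t\leq4a$.
\end{enumerate}
\end{theorem}
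\begin{proof}
(1) We may assume $a>0$. Choose a rational $\delta\in[a/13,a/12]$; we check \eqref{e:criterion} with $b=c$. Given $U$, define a linear form $\varphi$ on the polynomials of degree at most $p$ in a variable $z$ by
\[\varphi(z^j)=(\delta H)^jA^{p-j}\cdot U.\]
Since $\delta H$ and $A-\delta H$ are nef, $0\leq\varphi(z^j)\leq\varphi(1)$. Put $z_i=\delta/(a_i+\delta)$, so that $|z_i|\leq1/11$. By \eqref{e:relation}, $\varphi$ vanishes on the multiples of $\prod_i(z-z_i)$. Modulo this polynomial, Newton's interpolation formula reads
\[z^k\equiv\sum_{i=0}^{c-1}h_{k-i}(z_1,\ldots,z_{i+1})\,(z-z_1)\cdots(z-z_i),\]
where $h_{k-i}$ is the complete symmetric polynomial, a sum of $\binom ki$ monomials. Using $12^i\leq120^c10^{-i}$ for $i\leq c$, we obtain
\[\frac{\varphi(z^k)}{\varphi(1)}\leq\sum_{i=0}^{c-1}\binom ki11^{i-k}\Big(\frac{12}{11}\Big)^i\leq 11^{-k}\,120^c\Big(1+\frac1{10}\Big)^k=120^c\,10^{-k}.\]

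(2) We may assume $t>0$ and $a=|a_1|$. Fix $0<t'<t$, and let $Y=\PP(\E|_{X'})$, of dimension $m\geq8c-1$. Let $\beta\geq0$ be the multiple of the Fubini-Study form representing $t'H$ on $Y$. Adding to $\beta$ a K\"ahler form in the ample class $\xi-t'H$, we get a K\"ahler form $\omega\geq\beta$ in the class $\xi$. Below, harmonic forms, $L^2$ products and the Lefschetz operators $L,\Lambda$ refer to $\omega$.

The class $\prod_{i\geq2}(\xi-a_iH)$ is nonzero, as one sees on a fibre of $Y\to X'$. Let $\alpha$ be its harmonic representative, a form of degree $2c-2$. Put $\alpha_j=\Lambda^j\alpha/j!$ for $j\geq0$ and $\alpha_{-1}=0$, and choose $s\geq0$ for which $\|\alpha_s\|$ is largest. The form $\psi=L^{s+1}\alpha_s/(s+1)!$ is harmonic, whereas $(\omega-\frac{a_1}{t'}\beta)\wedge\alpha$ is exact by \eqref{e:relation}. Therefore
\begin{equation}\label{e:orthogonal}
|\langle\omega\wedge\alpha,\psi\rangle|=\frac a{t'}\,|\langle\beta\wedge\alpha,\psi\rangle|.
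\end{equation}
To estimate the two sides, let $\eta$ be a real $(1,1)$-form. At a given point, diagonalize it in a unitary frame: $\omega=\sum_{i=1}^m\omega_i$ and $\eta=\sum_i\mu_i\omega_i$. Let $L_i$ be the product with $\omega_i$, let $\Lambda_i$ be its adjoint and let $K_i=[\Lambda_i,L_i]$. These operators have norm $1$, those with different indices commute, and $[\Lambda_i,K_i]=-2\Lambda_i$. Hence $e^{u\Lambda}L_i=(L_i+uK_i-u^2\Lambda_i)e^{u\Lambda}$, and the coefficient of $u^{s+1}$ gives
\begin{equation}\label{e:commutator}
\frac{\Lambda^{s+1}(\eta\wedge\alpha)}{(s+1)!}=\sum_{i=1}^m\mu_i\,(L_i\alpha_{s+1}+K_i\alpha_s-\Lambda_i\alpha_{s-1}).
\end{equation}
The $L^2$ product of the left side with $\alpha_s$ is $\langle\eta\wedge\alpha,\psi\rangle$. For $\eta=\beta$ we have $0\leq\mu_i\leq1$, so by the choice of $s$
\[|\langle\beta\wedge\alpha,\psi\rangle|\leq3m\|\alpha_s\|^2.\]
For $\eta=\omega$, recall that $\sum_iK_i$ acts as $m-j$ on forms of degree $j$. The right side of \eqref{e:commutator} is then $L\alpha_{s+1}+(m-2c+2+s)\alpha_s$, so
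\[\langle\omega\wedge\alpha,\psi\rangle=(s+1)\|\alpha_{s+1}\|^2+(m-2c+2+s)\|\alpha_s\|^2\geq\frac{3m}4\|\alpha_s\|^2.\]
Now \eqref{e:orthogonal} yields $t'\leq4a$, and we let $t'$ tend to $t$.
\end{proof}

\section{Positivity of the normal bundle}\label{s:normal}

\noindent{\bf Notation.} From now on $X\subset\PP^{n+c}$ is a smooth variety of dimension $n\geq c\geq1$, with normal bundle $\N$ and homogeneous ideal $I\subset R=\CC[x_0,\ldots,x_{n+c}]$. We fix minimal homogeneous generators $f_1,f_2,\ldots$ of $I$, of degrees $d_1\leq d_2\leq\cdots$, and we view $df_i$ as a section of $\N^*(d_i)$. We denote by $\rho\geq c$ the projective dimension of $R/I$ over $R$.

\begin{remark}\label{r:basic}
We collect three standard facts.
\begin{itemize}
\item[(i)] The bundle $\N$ is a quotient of $\OO_X(1)^{n+c+1}$, so $\xi$ is very ample on $\PP(\N)$.
\item[(ii)] By the theorem of Barth and Larsen \cite{Ba,Lar}, $H^j(\PP^{n+c},\mathbb Z)\to H^j(X,\mathbb Z)$ is bijective for $j\leq n-c$. So, if $n\geq3c$, then $\N$ has Chern roots $a_1,\ldots,a_c$, and $\prod_i(z-a_i)$ has integer coefficients. The self-intersection formula gives $a_1\cdots a_c=\deg X$. In particular no $a_i$ is zero.
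\item[(iii)] Let $X'$ be a general linear section of dimension $n'\geq\rho$, regarded in its own $\PP^{n'+c}$. It is smooth and connected, with normal bundle $\N|_{X'}$. Since $R/I$ has depth $n+c+1-\rho$, the $n-n'$ linear forms are a regular sequence on $R/I$, and the quotient has depth at least $2$. So this quotient is the coordinate ring of $X'$. In particular the $f_i$ restrict to minimal generators of the ideal of $X'$, and $\rho$ does not change.
\end{itemize}
\end{remark}

\begin{definition}
A {\it test pair of level} $t\in\mathbb R$ consists of a smooth variety $W$, equipped with a morphism to $X$, and a line bundle $L$ on $W$ such that $tH-L$ is ample.
\end{definition}

\begin{remark}\label{r:cover}
Test pairs will be produced as follows. Let $\Delta$ be a big real divisor class on a variety $W_0$. By Kodaira's lemma and resolution of singularities, on some smooth birational model of $W_0$ the class $\Delta$ is the sum of an ample class and an effective $\QQ$-divisor with simple normal crossing support. The latter becomes integral on a smooth finite cover, by Kawamata's covering lemma \cite[Proposition 4.1.12]{La}. Thus there are a generically finite surjection $W\to W_0$, with $W$ smooth, and an effective integral divisor $D$ on $W$ such that $\Delta-D$ is ample.
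\end{remark}

\begin{lemma}\label{l:lepotier}
Assume that $\N\tw{-\tau}$ is nef. Let $k_1,\ldots,k_v$ be nonnegative integers with sum $w$, and let $(W,L)$ be a test pair of level at most $w\tau$. Then
\[H^j(W,\ext{k_1}\N^*\otimes\cdots\otimes\ext{k_v}\N^*\otimes L)=0\quad\text{for }j<\dim W-vc.\]
\end{lemma}
\begin{proof}
If $w=0$ this is Kodaira vanishing. If $w>0$, we may assume that $L=wL_0$ for a line bundle $L_0$: indeed this holds on a smooth finite cover \cite[Theorem 4.1.10]{La}, and cohomology injects under such covers. Then $\tau H-L_0$ is ample, so $\E=(\N\otimes L_0^{-1})^{\oplus v}$ is an ample bundle on $W$. Le Potier's theorem \cite[Theorem 7.3.5]{La} states that $H^j(W,\ext w\E^*)=0$ for $j<\dim W-\operatorname{rank}\E+w$, and our bundle is a direct summand of $\ext w\E^*$.
\end{proof}

In the next two statements we fix $0\leq m<c$ such that $df_1,\ldots,df_m$ are linearly independent at every point of $X$; this is no condition if $m=0$. We then have an exact sequence of vector bundles
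\begin{equation}\label{e:Q}
0\la\F=\bigoplus_{i\leq m}\OO_X(-d_i)\la\N^*\la\Q\la0.
\end{equation}

\begin{lemma}\label{l:complex}
There is a complex $0\to C_{\rho-1}\to\cdots\to C_0\to0$ on $X$, with homology sheaves $\HH_i$, such that:
\begin{enumerate}
\item $C_i$ is a sum of line bundles $\OO_X(-d)$ with $d\geq d_{m+1}+i$.
\item $C_0=\bigoplus_{j>m}\OO_X(-d_j)$ and $\HH_0=\Q$, the map $C_0\to\Q$ being given by the $df_j$.
\item $\HH_i$ has a finite filtration whose quotients are bundles $\ext l\Q(-e)$ with $1\leq l\leq i+1$ and $e\geq(i+1-l)d_1$.
\end{enumerate}
The formation of the $\HH_i$ commutes with pull-back along any morphism $W\to X$.
\end{lemma}
\begin{proof}
Let $J=(f_1,\ldots,f_m)$. Every component of $V(J)$ has dimension at least $n+c-m\geq c$, so it meets $X$, and $V(J)$ is smooth of codimension $m$ along $X$. Hence $f_1,\ldots,f_m$ is a regular sequence. From
\[0\la I/J\la R/J\la R/I\la0\]
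we see that $I/J$ has projective dimension at most $\max\{m,\rho-1\}=\rho-1$. Let $C_\bullet$ be its minimal free resolution, sheafified and restricted to $X$; then (1) holds by minimality. The natural map
\[\ext i\F=\mathcal Tor_i(\OO_{V(J)},\OO_X)\la\mathcal Tor_i(\OO_X,\OO_X)=\ext i\N^*,\]
where $\mathcal Tor$ is taken on $\PP^{n+c}$, is the exterior power of the inclusion in \eqref{e:Q}. So it is injective, and $\HH_i=\ext{i+1}\N^*/\ext{i+1}\F$. This bundle is filtered by the $\ext l\Q\otimes\ext{i+1-l}\F$ with $l\geq1$, whence (2) and (3). Finally, a bounded complex of vector bundles with locally free homology is locally split, which gives the last assertion.
\end{proof}

Lemma \ref{l:lepotier} applies to $\N^*$ up to level $\tau$. The complex above lets us go up to level $r\tau$, as long as we stay below the degree of the next generator, at a cost of $2r\rho$ in the range of vanishing.

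\begin{proposition}\label{p:vanishing}
Assume that $\N\tw{-\tau}$ is nef, where $0<\tau\leq d_1$. Let $r$ be a positive integer and $(W,L)$ a test pair of level $t\leq r\tau$. If the integers $l\geq1$ and $e\geq0$ satisfy $l\tau+e\geq t-d_{m+1}+\tau$, then
\[H^j(W,\ext l\Q(-e)\otimes L)=0\quad\text{for }j<\dim W-2r\rho.\]
\end{proposition}
\begin{proof}
For integers $0\leq u\leq r-1$, $0\leq l\leq c$ and $e\geq0$ consider the bundle
\[\G=\G(u,l,e)=\Q^{\otimes u}\otimes\ext l\Q(-e).\]
Call $\nu=(u+l)\tau+e$ its {\it size}, and let $g$ be the least nonnegative integer such that $\nu+g\tau\geq t$. We prove by induction on $g$ that
\begin{equation}\label{e:induction}
H^j(W,\G\otimes L)=0\quad\text{for }j<\dim W-(r+1+g)\rho,
\end{equation}
provided that either $g=0$, or $l\geq1$ and $\nu\geq t-d_{m+1}+\tau$. The proposition is the case $u=0$, since $l\geq1$ implies $g\leq r-1$.

Let $g=0$. The bundle $\Q$ is resolved by $\F\to\N^*$, and $\ext l\Q$ has a left resolution with $\operatorname{Sym}^i\F\otimes\ext{l-i}\N^*$ in homological degree $i$. The tensor product of these resolutions is a left resolution of $\G$. Its terms are sums of bundles
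\[(\N^*)^{\otimes(u-u')}\otimes\ext{l-i}\N^*(-e'),\qquad 0\leq u'\leq u,\quad0\leq i\leq l,\]
placed in homological degree $u'+i$, with $e'\geq e+(u'+i)\tau$. The pair $(W,L-e'H)$ has level $t-e'\leq(u-u'+l-i)\tau$. So by Lemma \ref{l:lepotier} such a bundle, tensored with $L$, has no cohomology in degrees less than $\dim W-(u-u'+1)c$. As $u'+i\leq(u'+1)c$, we get $H^j(W,\G\otimes L)=0$ for $j<\dim W-(u+2)c$, and \eqref{e:induction} follows.

Let $g>0$. Then $\nu<t\leq r\tau$, so $u+l\leq r-1$. Since we are in characteristic zero, $\G$ is a direct summand of $\Q\otimes\G'$, where $\G'=\G(u+l-1,0,e)$ has size $\nu-\tau$. By the two hypercohomology spectral sequences of $C_\bullet\otimes\G'\otimes L$, the group $H^j(W,\Q\otimes\G'\otimes L)$ vanishes if
\begin{align*}
H^{j+i}(W,C_i\otimes\G'\otimes L)&=0\quad\text{for }0\leq i\leq\rho-1,\\
H^{j+i+1}(W,\HH_i\otimes\G'\otimes L)&=0\quad\text{for }1\leq i\leq\rho-1.
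\end{align*}
By Lemma \ref{l:complex}, $C_i\otimes\G'$ is a sum of bundles $\G(u+l-1,0,e')$ of size at least $\nu-\tau+d_{m+1}\geq t$, to which the case $g=0$ applies. For $i\geq1$, the bundle $\HH_i\otimes\G'$ is filtered by bundles $\G(u+l-1,l',e')$ with $l'\geq1$ and of size at least $\nu+i\tau$, to which the induction hypothesis applies. All the cohomological degrees involved are at most $j+\rho$, so \eqref{e:induction} holds.
\end{proof}

Combining Proposition \ref{p:vanishing} with the results of Section \ref{s:nef}, we can compare the positivity of $\N$ with the initial degree of $I$.

\begin{theorem}\label{t:positive}
If $n\geq500400\rho$, then every Chern root of $\N$ has modulus at least $d_1/48$. Moreover, by taking successive general hyperplane sections of $X$ one reaches a variety of dimension $\lfloor n/16\rfloor$ on which $\N\tw{-d_1/12}$ is nef.
\end{theorem}
\begin{proof}
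Let $a>0$ be the least modulus of a Chern root of $\N$, and set
\[\tau=\min\{a/13,d_1\},\qquad t=\min\{625a/13,d_1\}\leq625\tau,\qquad b=1250\rho+1.\]
By Theorem \ref{t:roots}(1), $\N\tw{-\tau}$ is nef on a general linear section $X_1$ of dimension $n_1=\lfloor n/4\rfloor$. Note that $n_1\geq100b$. Put $Y=\PP(\N|_{X_1})$ and $k=\lceil0.48n_1\rceil>b$. We claim that every $k$-dimensional subvariety $U\subseteq Y$ satisfies
\begin{equation}\label{e:claim}
t^{k-b}H^k\cdot U\leq\binom kb\,\xi^{k-b}H^b\cdot U.
\end{equation}

If this fails, it also fails with some $0<t'<t$ in place of $t$. Cut $U$ with $k-b$ general members of the very ample system $|\xi|$, obtaining a variety $W_0$ of dimension $b$. Lemma \ref{l:count}, applied with $A=H$, $B=\xi$ and the parameter $1/t'$, shows that $qH-j\xi$ is effective on $W_0$ for some $q>0$ and $j>q/t$. So
\[tH-\xi=\frac tq(qH-j\xi)+\Big(\frac{tj}q-1\Big)\xi\]
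is big on $W_0$. By Remark \ref{r:cover} there is a test pair $(W,L)$ of level $t$ over $X_1$, with $\dim W=b$ and $L=\xi+D$ for an effective divisor $D$. The tautological quotient $\N\to\xi$ gives a nonzero section of $\N^*\otimes L$. On the other hand $t\leq d_1$, so by Remark \ref{r:basic}(iii) we can apply Proposition \ref{p:vanishing} to $X_1$, with $m=0$, $l=1$, $e=0$ and $r=625$. It gives $H^0(W,\N^*\otimes L)=0$, and this contradiction proves \eqref{e:claim}.

Now choose a rational $\delta\in[t/12,t/11]$ and let $A=\xi+\delta H$. If $U\subseteq Y$ has dimension $p\geq k$, then $A^{p-k}\cdot U$ is the class of an effective $k$-cycle with rational coefficients, to which \eqref{e:claim} applies. Since $\xi$ and $\delta H$ are nef with sum $A$, we obtain
\begin{align*}
(\delta H)^kA^{p-k}\cdot U&\leq\binom kb11^{b-k}\,\xi^{k-b}(\delta H)^bA^{p-k}\cdot U\\
&\leq\binom kb11^{b-k}A^p\cdot U\ \leq\ 110^b\,10^{-k}A^p\cdot U,
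\end{align*}
where the last step uses $\binom kb10^{-b}\leq(11/10)^k$. By Corollary \ref{c:nef}, $\N\tw{-t/12}$ is nef on a general linear section $X_2$ of $X_1$ of dimension $\lfloor n_1/4\rfloor=\lfloor n/16\rfloor$. Theorem \ref{t:roots}(2) now gives $t\leq48a<625a/13$. By the definition of $t$ this forces $t=d_1$, and both assertions follow.
\end{proof}

\section{Applications to Hartshorne's conjecture}\label{s:hartshorne}

We keep the notation of Section \ref{s:normal}.

\begin{theorem}\label{main}
Let $\lambda\geq1$ be a real number, and let $f_1,\ldots,f_s$ be the minimal generators of $I$ of degree at most $\lambda d_1$. If
\[n\geq400(\lambda+1300)\rho,\]
then $df_1,\ldots,df_s$ are linearly independent at every point of $X$. In particular $s\leq c$. If $s=c$, then $X$ is a complete intersection.
\end{theorem}
\begin{proof}
Let $0\leq m<\min\{s,c\}$, and assume that $df_1,\ldots,df_m$ are everywhere independent. Put $d=d_{m+1}$, and let $\sigma$ be the section of $\Q(d)$ induced by $df_{m+1}$. We show that $\sigma$ has no zeros.

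Suppose it has one. Then its zero locus has codimension at most $c$ in $X$. Let $X_2$ be the linear section given by Theorem \ref{t:positive}, on which $\N\tw{-\tau}$ is nef for $\tau=d_1/12$, and set $r=\lceil12\lambda\rceil+1$. Since $16(2r+2)\leq384\lambda+96$, we have $\dim X_2\geq(2r+2)\rho$. So $\sigma$ vanishes on a subvariety $W_0\subseteq X_2$ of dimension at least $(2r+1)\rho$. Let $\varepsilon=\min\{1,\tau\}$. By Remark \ref{r:cover} there are a generically finite surjection $W\to W_0$, with $W$ smooth, and an effective divisor $D$ on $W$ such that $\varepsilon H-D$ is ample. With $L=dH+D$, the pair $(W,L)$ is a test pair over $X_2$ of level $t=d+\varepsilon\leq r\tau$.

Let $C_\bullet$ be the complex of Lemma \ref{l:complex} for $X_2$, pulled back to $W$. We claim that both maps
\begin{equation}\label{e:injective}
H^0(W,C_0\otimes L)\la\mathbb H^0(W,C_\bullet\otimes L)\la H^0(W,\Q\otimes L)
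\end{equation}
are injective. For the first one it is enough that $H^{i-1}(W,C_i\otimes L)=0$ for $1\leq i\leq\rho-1$. This is Kodaira vanishing, because $C_i\otimes L$ is a sum of line bundles $L-d'H$ with $d'\geq d+1\geq t$. For the second one it is enough that $H^i(W,\HH_i\otimes L)=0$ for $1\leq i\leq\rho-1$. The quotients $\ext l\Q(-e)$ in the filtration of $\HH_i$ satisfy
\[l\tau+e\geq2\tau\geq t-d+\tau,\]
and $i<\dim W-2r\rho$, so this follows from Proposition \ref{p:vanishing}.

The summand of $C_0\otimes L$ corresponding to $f_{m+1}$ is $\OO_W(D)$, which has a nonzero section. The image of this section under \eqref{e:injective} is a multiple of the pull-back of $\sigma$ to $W$, hence it is zero. This contradiction shows that $\sigma$ has no zeros.

By induction on $m$, the differentials of the first $\min\{s,c\}$ generators are everywhere independent. Finally, suppose $s\geq c$. Then the scheme $V(f_1,\ldots,f_c)$ coincides with $X$ in a neighbourhood of $X$. Each of its components has dimension at least $n\geq c$, and so meets $X$. Hence this scheme is $X$. As the ideal of a complete intersection is saturated, $I=(f_1,\ldots,f_c)$, and $s=c$.
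\end{proof}

Taking $\lambda=d_c/d_1$ we get:

\begin{corollary}\label{c:ci}
If $n\geq400(d_c/d_1+1300)\rho$, then $X$ is a complete intersection. In particular, a smooth arithmetically Cohen-Macaulay variety with $d_c\leq200d_1$ is a complete intersection as soon as $n\geq6\cdot10^5c$.
\end{corollary}

The case $\lambda=1$ needs no information on the degrees.

\begin{corollary}\label{c:least}
If $n\geq6\cdot10^5\rho$, then:
\begin{enumerate}
\item Every hypersurface of degree $d_1$ containing $X$ is smooth along $X$.
\item $\dim_\CC I_{d_1}\leq c$, and equality holds only if $X$ is a complete intersection.
\item $d_1$ divides $\deg X$, and $\deg X\geq(d_1/48)^c$.
\end{enumerate}
\end{corollary}
\begin{proof}
The generators of degree $d_1$ form a basis of $I_{d_1}$, so (1) and (2) follow from Theorem \ref{main}. By (1) the bundle $\N^*(d_1)$ has a nowhere vanishing section, so its top Chern class $\prod_i(d_1-a_i)H^c$ is zero. Thus $d_1$ is a root of $\prod_i(z-a_i)$, which by Remark \ref{r:basic}(ii) has integer coefficients and constant term $\pm\deg X$. Hence $d_1$ divides $\deg X$. The inequality follows from $\deg X=\prod_i|a_i|$ and Theorem \ref{t:positive}.
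\end{proof}

\begin{remark}
We did not optimize the constants, but their order of growth in $\rho$ cannot be improved. For $c\geq2$ the Segre variety $\PP^1\times\PP^c\subset\PP^{2c+1}$ is smooth and arithmetically Cohen-Macaulay, so it has $\rho=c$ and $n=c+1$. Its ideal is minimally generated by $\binom{c+1}2>c$ quadrics. So the conclusions of Corollary \ref{c:ci} and of Corollary \ref{c:least}(2) fail for it.
\end{remark}

\begin{remark}
In Corollary \ref{c:ci} smoothness is only needed in low codimension. Let $X$ be an arithmetically Cohen-Macaulay variety which is nonsingular in codimension $k$, where $400(d_c/d_1+1300)c\leq k\leq\dim X$. A general linear section of dimension $k$ is smooth and has the same graded Betti numbers as $X$, so $X$ is a complete intersection.
\end{remark}

\end{document}
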